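\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools,mathrsfs}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\grad}{grad}
\newcommand{\ii}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fk}{\mathfrak k}
\newcommand{\sD}{\mathscr D}

\title[Toric gravitational instantons in higher dimensions]{Quotient Construction and Classification of Toric Gravitational Instantons in Dimensions Five and Higher}
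\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the complete simply connected Ricci-flat manifolds of dimension $n\ge5$ that have finite second Betti number and an effective isometric action of an $(n-2)$-torus. Nothing is assumed about curvature, volume growth or asymptotics. Every such metric has cubic or quartic volume growth and is given by an explicit quotient formula. A rod word and an end carry a metric if and only if they satisfy a stability condition, and the metric is then unique. For words in general position and cubic ends, stability is a system of linear inequalities. The proof reduces the Einstein equations and the removal of all conical singularities to one convex minimization over positive matrices. Among the resulting metrics are five-dimensional instantons of every second Betti number asymptotic to a twisted $\R^4\times S^1$.
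\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A torus acting effectively on a simply connected manifold of dimension $n\ge4$ has dimension at most $n-2$. When this bound is attained, the orbit space is a surface. Its boundary is divided into intervals, the rods, and one circle collapses over each rod. The lattice vectors that generate these circles form a word, which determines the manifold. We ask which words carry complete invariant Ricci-flat metrics, and what these metrics are.

The question has been studied most closely for $n=4$. After the discovery of the Chen--Teo metric \cite{ChenTeo}, harmonic-map methods produced a solution for arbitrary rod data, usually with conical singularities \cite{KL,LiSun}. Li and Sun removed the singularities for an infinite sequence of words \cite{LiSun}, and determined the possible ends when the curvature has finite energy \cite{LiSunCompact}. Chen and Dong treated complete toric metrics on $\R^4$ \cite{ChenDong}. Andersson, Dahl and Nilsson \cite{ADN} and Dunajski, Mason and Tod \cite{DMT} described the solutions by finite algebraic data. Aksteiner \cite{Aksteiner} proved that the asymptotically flat balance equations have a strictly convex potential. He also gave a sufficient condition for existence, subject to hypotheses on colliding rods, and certified several hundred solutions.

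Much less is known for $n\ge5$. The field equations still reduce to a harmonic map \cite{Harmark}. For stationary black holes there is an existence and uniqueness theory in which conical singularities may remain \cite{HY,KWY,KKRW}. Smooth Riemannian examples arise from particular black holes, from chains of Kaluza--Klein bubbles \cite{EHO} and from periodic solutions \cite{KRWY}. The Hankel and Pfaffian formulas of \cite{ADN,Aksteiner} are written for $2\times2$ Gram matrices. This paper solves the problem in every dimension $n\ge5$. The answer is Theorem~\ref{thm:main}, and it rests on three results.

The first is a construction. With $\mu_i^\pm=\sqrt{\rho^2+(z-z_i)^2}\pm(z-z_i)$, we obtain the Gram matrix of the Killing fields as the metric that
\[
 \diag(\mu_1^+,\dots,\mu_N^+,\mu_1^-,\dots,\mu_N^-,h,\rho^2)
\]
induces on a constant subquotient. Here $h$ is the metric at infinity on the bounded Killing fields. The Einstein equations follow from one matrix equation, because the second fundamental forms of the subspace and of the quotient cancel. The mechanism recalls the ADHM construction \cite{ADHM}, and the formula extends the positive bulk reconstruction of \cite{Aksteiner} to all dimensions.

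The second is a variational principle. The matrix equation is the critical-point equation of
\[
 \mathcal F_\ell(\Gamma)=\mathcal M(\Gamma)+2\sum_j\ell_j\log\kappa_j(\Gamma),
\]
where $\Gamma$ is a positive matrix, $\ell_j$ are the rod lengths and $2\pi\kappa_j$ are the cone angles. Every term is geodesically convex. A smooth metric therefore minimizes $\mathcal M$ subject to $\kappa_j\le1$, and its rod lengths are the Lagrange multipliers. A multiplier can vanish only on a subword that lies in a plane, and we determine exactly when this happens. The idea of testing such subwords against a scale-invariant model is due to Aksteiner. Here the test is proved necessary and sufficient by linear algebra, with no hypothesis on degenerating metrics.

The third is a converse. We show that completeness alone forces a metric with finitely many rods to come from the construction.

The argument also settles the four-dimensional balance problem for asymptotically flat and locally flat ends (Section~\ref{subsec:four}). It does not decide the toric Bando--Kasue--Nakajima conjecture on four-dimensional ALE metrics \cite{ADNBKN}.

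\paragraph{Conventions and organization.}
We identify a quadratic form with its bilinear form and write $Q(x)=Q(x,x)$. Angle brackets around a list of vectors denote their span. The notation $A\asymp B$ means that $C^{-1}B\le A\le CB$. Section~\ref{sec:statement} states the classification. Sections~\ref{sec:quotient}--\ref{sec:balance} construct the metrics and solve the balance problem. Section~\ref{sec:converse} proves the converse, and Section~\ref{sec:examples} gives applications.

\section{Rod words, ends and stability}\label{sec:statement}

Let $T=\ft/2\pi\Lambda$ be a torus of dimension $r=n-2\ge2$. A \emph{toric instanton} is a complete simply connected Ricci-flat $n$-manifold with $b_2<\infty$ and an effective isometric action of $T$.

\subsection{Rod words}
A \emph{word} is a sequence $W=(v_0,\dots,v_N)$ of vectors that span $\ft$, in which consecutive vectors are linearly independent. Their signs are immaterial. The word is \emph{integral} if it generates $\Lambda$ and each consecutive pair extends to a basis of $\Lambda$.

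Nodes $z_1<\dots<z_N$ divide the boundary of the half-plane $\{(\rho,z):\rho\ge0\}$ into rods numbered $0,\dots,N$. Take the product of the half-plane with $T$ and collapse the circle generated by $v_j$ over rod $j$. For an integral word this gives a simply connected manifold $M_W$ with $b_2=N+1-r$. Such manifolds are determined by their words up to equivariant diffeomorphism \cite{OR,HY}.

We use the Weyl form
\begin{equation}\label{eq:weyl}
 g=G+e^{2\nu}(d\rho^2+dz^2),\qquad \det G=\mathrm{const}\cdot\rho^2,
\end{equation}
where $G(\rho,z)$ is a positive form on $\ft$. Let $\Delta$ and $\nabla$ be the operators of $\R^3$ in cylindrical coordinates, and put $\sD=\rho(\partial_\rho+\ii\partial_z)$. The metric \eqref{eq:weyl} is Ricci-flat if and only if \cite{Harmark}
\begin{equation}\label{eq:einstein}
 \Delta G=\nabla G\,G^{-1}\nabla G,\qquad
 \sD\nu=-\tfrac12+\tfrac18\tr(G^{-1}\sD G)^2 .
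\end{equation}
The first equation says that $G$ is a harmonic map into the space of positive forms, with metric $|dG|^2=\tr(G^{-1}dG)^2$. This space has nonpositive curvature. We denote its distance by $d$.

\subsection{Ends}
An \emph{end datum} for $W$ is a subspace $\fk\subset\ft$ with a Euclidean metric $h$, of one of two types. Put $R=\sqrt{\rho^2+z^2}$ and $\mu^\pm=R\pm z$.

The datum is \emph{cubic} if $\fk=\ker u$ for a linear form with $|u(v_0)|=|u(v_N)|=1$. We choose signs so that $u(v_0)=u(v_N)=1$. The model metric is given by
\begin{equation}\label{eq:cubic}
 G_\infty(\xi)=\rho^2u(\xi)^2+h\Bigl(\xi-u(\xi)\frac{\mu^-v_0+\mu^+v_N}{2R}\Bigr),
 \qquad e^{2\nu_\infty}=1.
\end{equation}

The datum is \emph{quartic} if $v_0,v_N$ project to a basis of $\ft/\fk$. With $\alpha,\beta$ the dual basis, the model is
\begin{equation}\label{eq:quartic}
 G_\infty(\xi)=\mu^+\alpha(\xi)^2+\mu^-\beta(\xi)^2+h\bigl(\xi-\alpha(\xi)v_0-\beta(\xi)v_N\bigr),
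 \qquad e^{2\nu_\infty}=\frac1{2R}.
\end{equation}

The names refer to the volume growth. The first model is a quotient of a monopole bundle with fibre $\fk$ over the exterior of a ball in $\R^3$. The second is a flat quotient of $\R^4\times\fk$. The subspace $\fk$ may be irrational, and its position relative to $\Lambda$ records the twist at infinity.

A metric \emph{has end} $(\fk,h)$ if it agrees with the model up to a relative error $O(R^{-1})$ in suitable Weyl coordinates. Then $\fk$ consists of the bounded Killing fields in $\ft$, and $h$ is the limit of their Gram matrix.

\subsection{The classification}
Let $w_0,\dots,w_m$ be vectors in a plane with basis $w_0,w_m$, where $m\ge2$. Write $w_j=\alpha_jw_0+\beta_jw_m$, and collect the coefficients with $0<j<m$ into columns $\boldsymbol\alpha,\boldsymbol\beta$. Define
\begin{equation}\label{eq:lambda}
 \lambda(w_0,\dots,w_m)=\inf_{\Gamma>0}\ \max_{0<j<m}
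 \left(\frac{\det(\Gamma+\boldsymbol\alpha\boldsymbol\alpha^T)_{[j,m-1]}\,
 \det(\Gamma+\boldsymbol\beta\boldsymbol\beta^T)_{[1,j]}}{\det\Gamma}\right)^{1/2}.
\end{equation}
Here $\Gamma$ ranges over positive definite matrices of size $m-1$, and the subscripts select principal blocks. We show in Lemma~\ref{lem:bounds} that
\begin{equation}\label{eq:lambda-bounds}
 \max_{0<j<m}\bigl(|\alpha_j|+|\beta_j|\bigr)\le\lambda\le\|\boldsymbol\alpha\|+\|\boldsymbol\beta\|,
\end{equation}
with Euclidean norms on the right. A \emph{planar block} of $W$ is a subword $(v_p,\dots,v_q)$ with $q-p\ge2$ whose span is a plane with basis $v_p,v_q$.

\begin{definition}\label{def:stable}
The pair $(W,\fk)$ is \emph{stable} if both of the following hold.
\begin{itemize}
\item[(S1)] For a cubic end, $|u(v_j)|<1$ for $0<j<N$. For a quartic end, the image of $W$ in the plane $\ft/\fk$ has $\lambda<1$.
\item[(S2)] Every planar block of $W$ has $\lambda>1$.
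\end{itemize}
\end{definition}

Neither condition involves $h$. If no three consecutive vectors are coplanar, we say that $W$ is in \emph{general position}, and then (S2) is vacuous.

\begin{theorem}[Classification]\label{thm:main}
Let $n\ge5$.
\begin{enumerate}
\item Every toric instanton of dimension $n$ has an integral rod word and a cubic or quartic end.
\item Given an integral word $W$ and an end datum $(\fk,h)$, there is a toric instanton with this word and this end if and only if $(W,\fk)$ is stable.
\item This instanton is unique up to equivariant isometry. It is given by \eqref{eq:G} and \eqref{eq:nu}, where $\Gamma$ solves the convex problem \eqref{eq:program} and the rod lengths are its Lagrange multipliers.
\end{enumerate}
\end{theorem}

\section{The quotient construction}\label{sec:quotient}

Fix a word and an end datum. In Sections~\ref{sec:quotient}--\ref{sec:balance} the word need not be integral, and $r=2$ is allowed.

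\subsection{The algebraic data}
Let $e_0,\dots,e_N$ be the standard basis of $\R^{N+1}$, with coordinates $c_0,\dots,c_N$. Define
\[
 V:\R^{N+1}\to\ft,\qquad Ve_j=v_j,\qquad E=V^{-1}(\fk).
\]
We pull back $u,\alpha,\beta,h$ by $V$ without changing their names, and write $u_j=u(e_j)$. The form $h$ on $E$ is semidefinite, with kernel $\ker V$. In the cubic case $\dim E=N$, and we put $\epsilon=e_0-e_N\in E$. In the quartic case $\dim E=N-1$, and we put $u=0$ and $\epsilon=0$.

For a positive form $\Gamma$ on $E$, set $t=\Gamma(\epsilon,\cdot)\in E^*$. Extend $\Gamma$ to $\R^{N+1}$ in two ways:
\[
\begin{array}{lll}
 \text{cubic:}&\Gamma_+(c)=\Gamma(c-u(c)e_N),&\Gamma_-(c)=\Gamma(c-u(c)e_0);\\[2pt]
 \text{quartic:}&\Gamma_+(c)=\Gamma(\pi c)+\alpha(c)^2,&\Gamma_-(c)=\Gamma(\pi c)+\beta(c)^2,
\end{array}
\]
where $\pi c=c-\alpha(c)e_0-\beta(c)e_N$. The kernels of $\Gamma_+$ and $\Gamma_-$ are $\R e_N$ and $\R e_0$. The Gram--Schmidt process gives unique decompositions
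\[
 \Gamma_+=\sum_{i=1}^Na_i^2,\qquad \Gamma_-=\sum_{i=1}^Nb_i^2,
\]
in which $a_i$ is a linear form in $c_0,\dots,c_{i-1}$, $b_i$ is a linear form in $c_i,\dots,c_N$, and the coefficients $\mathring a_i=a_i(e_{i-1})$ and $\mathring b_i=b_i(e_i)$ are positive. Write $a,b$ for the corresponding maps to $\R^N$. By construction,
\begin{equation}\label{eq:pairing}
 a(y)\cdot a(c)-b(y)\cdot b(c)=t(y)u(c)\qquad(y\in E,\ c\in\R^{N+1}).
\end{equation}
Since $v_{i-1}$ and $v_i$ are independent, triangularity also gives
\begin{equation}\label{eq:support}
 a_k(c)=0\ (k<i),\quad b_k(c)=0\ (k>i),\quad Vc=0\quad\Longrightarrow\quad c=0.
\end{equation}

Let $D_j^+$ be the Gram determinant of $e_j,\dots,e_{N-1}$ for $\Gamma_+$, and let $D_j^-$ be that of $e_1,\dots,e_j$ for $\Gamma_-$. A unimodular change of basis shows that $D_0^+=D_N^-$. This common value $D$ is the determinant of $\Gamma$ in a fixed basis of $E$. Put
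\begin{equation}\label{eq:kappa}
 \kappa_j=\prod_{i\le j}\frac{\mathring b_i}{\mathring a_i}
 =\Bigl(\frac{D_j^+D_j^-}{D}\Bigr)^{1/2},\qquad\text{so that}\quad\kappa_0=\kappa_N=1.
\end{equation}
In the quartic case $\kappa_j$ is the expression in \eqref{eq:lambda}.

The \emph{matrix equation} for $\Gamma$ and nodes $z_1\le\dots\le z_N$ is
\begin{equation}\label{eq:matrix}
 h-t^2=2\sum_{i=1}^Nz_i\,(a_i^2-b_i^2)\qquad\text{on }E.
\end{equation}
Put $R_i=\sqrt{\rho^2+(z-z_i)^2}$ and $\mu_i^\pm=R_i\pm(z-z_i)$. Because $\sum a_i^2=\sum b_i^2$ on $E$, equation \eqref{eq:matrix} says that two expressions for a form $\mathcal B(\rho,z)$ on $E$ agree:
\begin{equation}\label{eq:B}
 \mathcal B=\sum_i(\mu_i^+a_i^2+\mu_i^-b_i^2)+h=\sum_i(\mu_i^-a_i^2+\mu_i^+b_i^2)+t^2.
\end{equation}

Given a solution of \eqref{eq:matrix} with distinct nodes, define its \emph{quotient metric} by
\begin{align}
 G(\xi)&=\min_{Vc+k=\xi,\ k\in\fk}\Bigl\{\sum_i\bigl(\mu_i^+a_i(c)^2+\mu_i^-b_i(c)^2\bigr)+h(k)+\rho^2u(c)^2\Bigr\},\label{eq:G}\\
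 e^{2\nu}&=k_0\,\frac{\det\mathcal B}{R_1\cdots R_N}.\label{eq:nu}
\end{align}
The constant $k_0>0$ is fixed in Proposition~\ref{prop:axis}.

\subsection{The Einstein equations}
\begin{proposition}\label{prop:einstein}
The quotient metric is Ricci-flat for $\rho>0$.
\end{proposition}
\begin{proof}
Give $\mathcal V=\R^N\oplus\R^N\oplus\fk\oplus\R$ the metric $\mathcal G=\diag(\mu_i^+,\mu_i^-,h,\rho^2)$, omitting the last summand in the quartic case. The functions $\log\mu_i^\pm$ and $\log\rho$ are harmonic, so $\mathcal G$ satisfies the first equation of \eqref{eq:einstein}. Let $\mathcal V_1$ be the constant subspace of vectors $(a(c),b(c),k,u(c))$. For $y\in E$ put
\[
 X(y)=\bigl(a(y),b(y),-Vy,0\bigr),\qquad
 Y(y)=\Bigl(\frac{\rho\,a_i(y)}{\mu_i^+},-\frac{\rho\,b_i(y)}{\mu_i^-},0,-\frac{t(y)}\rho\Bigr).
\]
The map $(c,k)\mapsto Vc+k$ identifies $\mathcal V_1/X(E)$ with $\ft$, and $G$ is the induced metric. By \eqref{eq:pairing} and a dimension count, $Y(E)=\mathcal V_1^\perp$. Since $\mu_i^+\mu_i^-=\rho^2$, equation \eqref{eq:B} gives $\mathcal G(X(y))=\mathcal G(Y(y))=\mathcal B(y)$.

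The operator $A=\mathcal G^{-1}\sD\mathcal G$ is diagonal, with entries
\[
 (\mu_i^-+\ii\rho)/R_i,\qquad(\mu_i^+-\ii\rho)/R_i,\qquad0,\qquad2.
\]
A componentwise check gives $AY=\ii AX+2Y$. At a given point decompose $\mathcal V=X(E)\oplus H\oplus Y(E)$ orthogonally, and use orthonormal bases of $(E,\mathcal B)$ and $H$. Since $A$ is complex symmetric, this relation forces
\begin{equation}\label{eq:A}
 A=\begin{pmatrix}S&P^T&\ii S\\P&Q&\ii P\\\ii S&\ii P^T&2-S\end{pmatrix}.
\end{equation}
Here $\tr S=\sD\log\det\mathcal B$, and $Q=G^{-1}\sD G$ under the identification $H\cong\ft$.

Let $x\in H$ represent $\xi\in\ft$. Differentiating the minimum \eqref{eq:G} twice gives
\[
 \rho^2\Delta G(\xi)=\rho^2(\Delta\mathcal G)(x)-2|P^Tx|^2=|Ax|^2-2|P^Tx|^2=|Qx|^2,
\]
with Hermitian norms. This is the first equation of \eqref{eq:einstein}. Next, $\tr Q=\tr A-2\dim E=2$, so $\det G$ is a constant multiple of $\rho^2$.

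Finally, we compute $\tr A^2$ from \eqref{eq:A} and from the diagonal entries:
\[
 \tr Q^2+4\dim E-4\tr S=\tr A^2=4(\dim E+1)-4\sum_i\sD\log R_i.
\]
This is the second equation of \eqref{eq:einstein} for the function \eqref{eq:nu}.
\end{proof}

\subsection{The axis}
\begin{proposition}\label{prop:axis}
In a basis of $\ft$ beginning with $v_{i-1},v_i$, the quotient metric satisfies
\begin{equation}\label{eq:tame}
 G\asymp\diag(\mu_i^+,\mu_i^-,1,\dots,1)
\end{equation}
locally near the node $z_i$ and the two adjacent open rods. For one choice of $k_0$, the cone angle of $v_j$ along rod $j$ is $2\pi\kappa_j$ for all $j$. If $W$ is integral and every $\kappa_j=1$, the metric extends smoothly to $M_W$.
\end{proposition}
\begin{proof}
Averaging the two expressions in \eqref{eq:B} gives
\[
 \mathcal B=\sum_kR_k(a_k^2+b_k^2)+\tfrac12(h+t^2).
\]
By \eqref{eq:support}, this form is positive on the closed half-plane, nodes included. In the region under consideration, $G$ and $C=2R_ie^{2\nu}>0$ are therefore analytic functions of $s_\pm=\mu_i^\pm$.

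In that region the functions $\mu_k^-$ with $k<i$ and $\mu_k^+$ with $k>i$ are divisible by $\rho^2=s_+s_-$. Evaluate \eqref{eq:G} at $\xi=v_{i-1}$, writing $c=e_{i-1}+y$ with $y\in E$. As a polynomial in $y$, the expression to be minimized has constant term $s_+(\mathring a_i^2+O(s_-))$, and its linear term is divisible by $s_+$. The same reasoning applies to $v_i$. Hence
\[
 G(v_{i-1})=s_+A_+,\qquad G(v_i)=s_-A_-,\qquad A_+(0,0)=\mathring a_i^2,\qquad A_-(0,0)=\mathring b_i^2,
\]
with $A_\pm$ analytic. Since $G\ge0$, the whole rows $G(v_{i-1},\cdot)$ and $G(v_i,\cdot)$ are divisible by $s_+$ and $s_-$ respectively. Together with $\det G=\mathrm{const}\cdot s_+s_-$, this proves \eqref{eq:tame}.

With $s_\pm=r_\pm^2$, the base metric is $C(dr_+^2+dr_-^2)$. The cone angles on the rods $s_\pm=0$ are thus $2\pi\sqrt{A_\pm/C}$. They are constant along each rod, because on a rod with vector $v$ the second equation of \eqref{eq:einstein} gives $2\nu_z=\partial_z\log(G(v)/\rho^2)$. Evaluation at the node shows that the angle on rod $i$ is $\mathring b_i/\mathring a_i$ times the angle on rod $i-1$. Choose $k_0$ so that the angle on rod $0$ is $2\pi$.

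If all angles equal $2\pi$, then $A_\pm-C$ is divisible by $s_\pm$. Let $\phi_+,\phi_-$ be the angles of $v_{i-1},v_i$ in a lattice basis. The metric is $C\sum_\pm(dr_\pm^2+r_\pm^2d\phi_\pm^2)$ plus a quadratic expression, with analytic coefficients, in the smooth forms $r_\pm^2d\phi_\pm$ and the remaining angular differentials. It is therefore smooth on $\mathbb C^2\times T^{r-2}$ near the orbits in question, and it is nondegenerate by \eqref{eq:tame}.
\end{proof}

We call a solution of \eqref{eq:matrix} \emph{balanced} if its nodes are distinct and every $\kappa_j=1$.

\subsection{The end}
The uniformity in the next statement is needed in Section~\ref{sec:converse}.

\begin{proposition}\label{prop:end}
The quotient metric has end $(\fk,h)$. If $|z_i|\le L$ for all $i$, with $L>0$, and $\omega=h(\epsilon)^{1/2}$, then
\begin{equation}\label{eq:uniform}
 d(G,G_\infty)\le C(r)\,\frac{L+\omega}R\qquad\text{for }R\ge2L+\omega.
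\end{equation}
\end{proposition}
\begin{proof}
Equation \eqref{eq:matrix} gives $|h-t^2|\le4L\Gamma$. Evaluating at $\epsilon$ yields $\Gamma(\epsilon)\le\omega+4L$. Since $t^2\le\Gamma(\epsilon)\Gamma$, it follows that $h\le(\omega+8L)\Gamma$.

Because $\partial_z\log\mu^\pm=\pm1/R$, replacing each $\mu_i^\pm$ by $\mu^\pm$ changes \eqref{eq:G} by a relative error $O(L/R)$. The sum in \eqref{eq:G} then becomes
\[
 \mu^+\Gamma_+(c)+\mu^-\Gamma_-(c)=2R\,\Gamma(y)+
 \begin{cases}\rho^2\Gamma(\epsilon)u(c)^2/2R&\text{(cubic)},\\ \mu^+\alpha(c)^2+\mu^-\beta(c)^2&\text{(quartic)},\end{cases}
\]
where $y=c-u(c)(\mu^-e_0+\mu^+e_N)/2R$ and $y=\pi c$ respectively. For $k\in\fk$, the minimum of $2R\,\Gamma(y)+h(k-Vy)$ over $y\in E$ lies between $h(k)\bigl(1+\frac{\omega+8L}{2R}\bigr)^{-1}$ and $h(k)$. This proves \eqref{eq:uniform}.

Since $\mathcal B=2R\,\Gamma+O(1)$, the ratio $e^{2\nu}/e^{2\nu_\infty}$ is a constant plus $O(R^{-1})$. The constant is one, because both metrics have cone angle $2\pi$ on rod $0$.
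\end{proof}

In particular, a balanced solution for an integral word defines a complete metric, and hence a toric instanton.

\section{The variational problem}\label{sec:variational}

We now regard $\Gamma$ as a point of the symmetric space of positive forms on $E$. Its metric is $\tr(\Gamma^{-1}d\Gamma)^2$. Its geodesics are the curves $\Gamma_s=\sum_ke^{s\theta_k}\eta_k^2$, where the $\eta_k$ form a basis of $E^*$. For $\ell=(\ell_1,\dots,\ell_{N-1})$ define
\[
 \mathcal M=\tfrac12\bigl(\tr(\Gamma^{-1}h)+\Gamma(\epsilon)\bigr),\qquad
 I_j=\log\kappa_j^2,\qquad \mathcal F_\ell=\mathcal M+\sum_{j=1}^{N-1}\ell_jI_j.
\]
For a subspace $F\subset\R^{N+1}$ write $F_{\le j}=F\cap\langle e_0,\dots,e_j\rangle$ and $F_{\ge j}=F\cap\langle e_j,\dots,e_N\rangle$.

\subsection{Convexity and properness}
The proof of properness below is a slope computation of the kind used in Kempf--Ness theory \cite{KN}.

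\begin{proposition}\label{prop:convex}
The functions $\mathcal M$ and $I_j$ are geodesically convex. With $\ell_j=z_{j+1}-z_j$, equation \eqref{eq:matrix} is equivalent to $\grad\mathcal F_\ell=0$. If every $\ell_j>0$, then $\mathcal F_\ell$ has compact sublevel sets and exactly one critical point, its minimum.
\end{proposition}
\begin{proof}
Along a geodesic, $\mathcal M$ and the $D_j^\pm$ are sums of exponentials with nonnegative coefficients; for $D_j^\pm$ this is the Cauchy--Binet formula. The determinant $D$ is a single exponential. This proves convexity.

The vectors dual to the forms $a_i$ with $i>j$ are a $\Gamma_+$-orthonormal basis of $\langle e_j,\dots,e_N\rangle/\R e_N$. Their projections to $E$ represent the forms $a_i|_E$ with respect to $\Gamma$. Hence $\grad\log D_j^+=\sum_{i>j}a_i^2$ on $E$, and similarly $\grad\log D_j^-=\sum_{i\le j}b_i^2$. We obtain
\[
 \grad I_j=\sum_{i\le j}(b_i^2-a_i^2),\qquad\grad\mathcal M=\tfrac12(t^2-h).
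\]
Summation by parts turns $\grad\mathcal F_\ell=0$ into \eqref{eq:matrix}.

Let every $\ell_j>0$. An unbounded closed convex set contains a ray, so it suffices to show that $\mathcal F_\ell\to\infty$ along every nonconstant ray $\Gamma_s$. Let $F_\theta\subset E$ be the common kernel of the $\eta_k$ with $\theta_k>\theta$. Each $I_j$ is $O(s)$. The function $\mathcal M$ grows exponentially unless
\[
 F_\theta\subset\ker V\quad(\theta<0),\qquad\epsilon\in F_\theta\quad(\theta>0),
\]
so we may assume these two conditions.

Put $\widehat F_\theta=F_\theta+\langle e_0,e_N\rangle$. On $\R^{N+1}/\R e_N$, the vectors whose $\Gamma_+$-norm squared is $O(e^{s\theta})$ form the image of $F_\theta$ when $\theta<0$, and the image of $\widehat F_\theta$ when $\theta>0$. The same holds for $\Gamma_-$ on $\R^{N+1}/\R e_0$. The logarithm of the Gram determinant of a subspace has asymptotic slope $\int\theta\,dm(\theta)$, where $m(\theta)$ is the dimension of its intersection with this filtration. After integration by parts, the asymptotic slope of $I_j$ is
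\[
 \int_{-\infty}^0\delta_j(F_\theta)\,d\theta+\int_0^\infty\bigl(\delta_j(\widehat F_\theta)+1\bigr)\,d\theta,
\]
where
\[
 \delta_j(F)=\dim F-\dim F_{\le j}-\dim F_{\ge j}
 =\dim\frac F{F_{\le j}+F_{\ge j}}-\dim(F\cap\R e_j).
\]

The space $\ker V$ contains no nonzero vector supported on two consecutive indices. So the first integrand is nonnegative. If it vanishes for all $j$, then successively $F_\theta=(F_\theta)_{\ge1}=\dots=(F_\theta)_{\ge N-1}=0$. The second integrand is also nonnegative. If it vanishes for all $j$, then $\widehat F_\theta$ contains every $e_j$, so $F_\theta=E$. Some $\theta_k$ is nonzero, and therefore $\sum\ell_jI_j$ has positive slope.

It follows that a minimum exists. Two critical points would be joined by a segment of minima. By analyticity $\mathcal F_\ell$ would be constant on the whole geodesic, which is impossible.
\end{proof}

Thus every word, end datum and set of distinct nodes has exactly one quotient metric. Applied to a planar block with $\fk=0$, the proposition also shows that the infimum \eqref{eq:lambda} is attained for such a block.

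\begin{remark}
The function $-\frac12\min_\Gamma\mathcal F_\ell$ is convex in $\ell$, with partial derivatives $-\log\kappa_j$. For asymptotically flat four-manifolds it is therefore the cone potential of \cite{Aksteiner}, up to an additive constant.
\end{remark}

\subsection{Bounds on the cone angles}
\begin{lemma}\label{lem:bounds}
\begin{enumerate}
\item In the cubic case $\kappa_j\ge|u_j|$. For $u_j\ne0$, equality holds exactly when $E_{\le j}\perp E_{\ge j}$. Moreover $\inf_\Gamma\max_{0<j<N}\kappa_j=\max_{0<j<N}|u_j|$.
\item The bounds \eqref{eq:lambda-bounds} hold. The lower bound is an equality if $\alpha_j,\beta_j>0$ and $\beta_j/\alpha_j$ is strictly increasing for $0<j<m$.
\end{enumerate}
Consequently, for either type of end, \textup{(S1)} holds if and only if some $\Gamma$ has $\kappa_j<1$ for $0<j<N$.
\end{lemma}
\begin{proof}
(1) The determinants $D_j^-$ and $D_j^+$ are Gram determinants for $\Gamma$ of bases of $E_{\le j}$ and $E_{\ge j}$. The union of these bases has determinant $\pm u_j$ relative to the basis that defines $D$. Fischer's inequality gives the bound and its equality case.

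For the infimum, take the vectors $e_j/u_j-e_{j'}/u_{j'}$, where $j<j'$ are successive indices at which $u$ is nonzero, and the vectors $e_j$ with $u_j=0$. Declare them orthogonal, of squared length $1$ and $s$ respectively. Then $\kappa_j=|u_j|$ when $u_j\ne0$, and $\kappa_j^2=O(s)$ otherwise. Let $s\to0$.

(2) The choice $\Gamma=sI$ gives $\kappa_j^2\le(s+\|\boldsymbol\alpha\|^2)(s+\|\boldsymbol\beta\|^2)/s$. Optimizing in $s$ proves the upper bound.

For the lower bound, note that $\Gamma_+-\Gamma_-=\alpha^2-\beta^2$. The forms $\Gamma_\pm$ thus agree on $\ker(\alpha+\beta)$, and they are the two cubic extensions of their common restriction, with $u=\alpha+\beta$. Part (1) gives $\kappa_j\ge|\alpha_j+\beta_j|$. Reversing the sign of the last vector gives $\kappa_j\ge|\alpha_j-\beta_j|$.

In the monotone case put $u_j=\alpha_j+\beta_j$ and $\gamma_i=\beta_i/u_i-\beta_{i-1}/u_{i-1}>0$. The forms
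\[
 a_i=\sqrt{\gamma_i}\sum_{j<i}u_jc_j,\qquad b_i=\sqrt{\gamma_i}\sum_{j\ge i}u_jc_j
\]
satisfy $\sum(a_i^2-b_i^2)=\alpha^2-\beta^2$. They therefore come from a positive form on $E$, and for this form $\kappa_j=u_j$.
\end{proof}

For $n=4$ the two lower bounds are the angular bound of \cite{Aksteiner} and the diamond inequality of \cite{Aksteiner,ADN4}.

\section{Balance and stability}\label{sec:balance}

Balanced solutions arise from the convex problem
\begin{equation}\label{eq:program}
 \text{minimize }\mathcal M(\Gamma)\quad\text{subject to}\quad I_j(\Gamma)\le0\quad(0<j<N).
\end{equation}
We must decide when all its multipliers are positive.

\subsection{Splitting along a block}
For a subword $C=(v_p,\dots,v_q)$ with $q-p\ge2$, put
\[
 J=\{p+1,\dots,q\},\qquad E_C=\ker V\cap\langle e_p,\dots,e_q\rangle.
\]
We say that $\Gamma$ \emph{splits along} $C$ if $C$ spans a plane and the forms $t$ and $a_i,b_i$ with $i\notin J$ vanish on $E_C$. In that case $\dim E_C=|J|-1$. For a planar block, we write $\alpha_C,\beta_C,\pi_C$ for the quartic data of $C$, regarded as a word with $\fk=0$. Determinants on $E_C$ refer to the basis $\pi_Ce_j$, $p<j<q$.

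\begin{lemma}\label{lem:split}
If $\Gamma$ splits along $C$, then $C$ is a planar block. There are $\sigma_\pm>0$ such that, for $p\le j\le q$,
\begin{equation}\label{eq:split}
 \frac{\kappa_j^2}{\kappa_p^2}
 =\frac{\det(\Gamma\circ\pi_C+\sigma_+\alpha_C^2)_{[j,q-1]}\,\det(\Gamma\circ\pi_C+\sigma_-\beta_C^2)_{[p+1,j]}}{\sigma_+\det\Gamma|_{E_C}}.
\end{equation}
They satisfy $\sigma_+\det\Gamma|_{E_C}=D_p^+/D_q^+$ and $\sigma_-/\sigma_+=\kappa_q^2/\kappa_p^2$.
\end{lemma}
\begin{proof}
Consider the forms $\sum_Ja_i^2$ and $\sum_Jb_i^2$ on $\langle e_p,\dots,e_q\rangle$. Their kernels are $\R e_q$ and $\R e_p$. By \eqref{eq:pairing} their difference has $E_C$ in its kernel, so it descends to the span of $C$. It is positive on $v_p$ and negative on $v_q$, and hence these vectors are independent.

It also follows that $e_p\perp E_C$ for the first form and $e_q\perp E_C$ for the second. The two forms therefore equal $\Gamma\circ\pi_C+\sigma_+\alpha_C^2$ and $\Gamma\circ\pi_C+\sigma_-\beta_C^2$ for some $\sigma_\pm>0$. Their minors in \eqref{eq:split} are $\prod_{j<i\le q}\mathring a_i^2$ and $\prod_{p<i\le j}\mathring b_i^2$, and the assertions follow from \eqref{eq:kappa}.
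\end{proof}

\begin{lemma}[Coincident nodes]\label{lem:collision}
Let $\Gamma$ be a critical point of $\mathcal F_\ell$ with $\ell_j\ge0$, $I_j\le0$ and $\ell_jI_j=0$ for all $j$. If some $\ell_j$ vanishes, then $W$ has a planar block with $\lambda\le1$.
\end{lemma}
\begin{proof}
Let $z_{p+1}=\dots=z_q$ be a maximal run of at least two equal nodes, and evaluate \eqref{eq:B} at that point of the axis:
\[
 2\sum_{i\le p}R_ia_i^2+2\sum_{i>q}R_ib_i^2+h=2\sum_{i>q}R_ia_i^2+2\sum_{i\le p}R_ib_i^2+t^2.
\]
The kernel of the left side is $E_C$. The right side is a sum of at most $\dim E+1-|J|$ nonzero squares. Hence $\dim E_C\ge|J|-1$, which means that $C$ spans a plane. Every square on either side vanishes on $E_C$, so $\Gamma$ splits along $C$.

By maximality of the run, $\kappa_p=\kappa_q=1$, and so $\sigma_+=\sigma_-$. By \eqref{eq:split}, the matrix $\sigma_+^{-1}\Gamma|_{E_C}$ gives the values $\kappa_j\le1$ in \eqref{eq:lambda}.
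\end{proof}

\begin{lemma}[Replacement of a block]\label{lem:replace}
If $\Gamma$ is a balanced solution and $C$ is a planar block with $\lambda\le1$, then $\Gamma$ splits along $C$.
\end{lemma}
\begin{proof}
Delete $v_{p+1},\dots,v_{q-1}$ from $W$, and use primes for the data of the shorter word. Its space is $E'=\{y\in E:y_j=0\text{ for }p<j<q\}$, and $E=E'\oplus E_C$. Give $E'$ the quotient form $\Gamma'(y)=\min_{x\in E_C}\Gamma(y+x)$. Then $\Gamma'_\pm$ are the quotients of $\Gamma_\pm$ by $E_C$. For $j\le p$ we have
\[
 D_j^+=(D_j^+)'\det\Gamma|_{E_C},\qquad D=D'\det\Gamma|_{E_C},\qquad D_j^-\ge(D_j^-)'.
\]
Thus $\kappa_j'\le\kappa_j=1$, and symmetrically for $j\ge q$.

Let $\Gamma_C$ attain the infimum \eqref{eq:lambda} for $C$. Consider the orthogonal sum $\widetilde\Gamma=\Gamma'\oplus\sigma\Gamma_C$ with $\sigma>0$. For both extensions $\widetilde\Gamma_\pm$, the space $E_C$ is orthogonal to all $e_j$ with $j\le p$ or $j\ge q$. Hence $\widetilde\Gamma$ splits along $C$, and $\widetilde\kappa_j=\kappa_j'$ for those $j$. Its constants $\sigma_\pm$ depend only on $\Gamma'$, so we may choose
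\[
 \sigma=\sigma_+/\widetilde\kappa_p^{\,2}=\sigma_-/\widetilde\kappa_q^{\,2}\ge\sigma_\pm.
\]
Replacing $\sigma_\pm$ by $\sigma$ in the numerator of \eqref{eq:split} shows that $\widetilde\kappa_j\le\lambda\le1$ for $p<j<q$.

Since $E_C\subset\ker h$, we have $\tr(\widetilde\Gamma^{-1}h)=\tr(\Gamma^{-1}h)$. Also $\widetilde\Gamma(\epsilon)\le\Gamma(\epsilon)$. Therefore $\mathcal F_\ell(\widetilde\Gamma)\le\mathcal F_\ell(\Gamma)$, and Proposition~\ref{prop:convex} gives $\Gamma=\widetilde\Gamma$.
\end{proof}

\begin{lemma}[Distinct nodes]\label{lem:rigid}
If a solution of \eqref{eq:matrix} with distinct nodes splits along some subword, then $h=t^2$ on $E$.
\end{lemma}
\begin{proof}
Let $Z=\diag(z_i)$. The spaces $a(E_C)$ and $b(E_C)$ are hyperplanes in the coordinate subspace $\R^J$. Let $n_+,n_-\in\R^J$ be their unit normals. For $y\in E_C$ write
\[
 Za(y)=a(Z_Cy)+s_+(y)n_+,\qquad Zb(y)=b(Z_Cy)+s_-(y)n_-.
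\]
The self-adjoint operator $Z_C$ is the same in both formulas, because $h$ and $t$ vanish on $E_C$ in \eqref{eq:matrix}. Computing the traces of $Z$ and $Z^2$ on $\R^J$ from each decomposition gives $|s_+|=|s_-|$.

These two forms are nonzero. Otherwise an eigenvector $y$ of $Z_C$ would have $a(y)$ and $b(y)$ supported at one common index, contrary to \eqref{eq:support}.

Pairing \eqref{eq:matrix} with $y\in E_C$ and $x\in E$ gives
\[
 s_+(y)\,n_+\!\cdot a(x)=s_-(y)\,n_-\!\cdot b(x).
\]
Suppose both sides vanish identically. Then $a(E)\ne\R^N$, so the end is quartic, and $n_+,n_-$ are proportional to $a(e_0),b(e_N)$. Since $a_1(e_0)$ and $b_N(e_N)$ are nonzero, $C$ is the whole word. Then $E=E_C$ and $h=0=t^2$, as required.

Otherwise we can choose the sign of $n_-$ so that $s_+=s_-$ and $n_+\cdot a=n_-\cdot b$ on $E$. There is then an orthogonal matrix $O$ with $Oa=b$ on $E$ and $On_+=n_-$. The symmetric matrix $K=Z-O^TZO$ preserves $\R^J$, annihilates $a(E_C)$ and has trace zero on $\R^J$. It therefore annihilates $\R^J$. In particular $Of=\pm f$ for a coordinate vector $f\in\R^J$.

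By \eqref{eq:matrix}, $2a(x)\cdot Ka(x)=h(x)-t(x)^2$. So $K$ is nonnegative on the hyperplane $a(\ker t)$ of $\R^N$. The vector $f$ does not lie in this hyperplane: if $f=a(x)$ with $t(x)=0$, then $h(x)=0$, contrary to \eqref{eq:support}. Hence $K\ge0$ on $\R^N$. As $\tr K=0$, we conclude that $K=0$.
\end{proof}

\subsection{Solution of the balance problem}
The rank of $h$ on $E$ is $\dim\fk$. The equality $h=t^2$ is therefore impossible when $r\ge3$.

\begin{theorem}[Balance]\label{thm:balance}
Suppose that $r\ge3$, or more generally that no balanced solution has $h=t^2$. Then a balanced solution exists if and only if $(W,\fk)$ is stable. It is unique up to translation of the nodes, and it solves \eqref{eq:program} with multipliers $\ell_j=z_{j+1}-z_j$.
\end{theorem}
\begin{proof}
Assume stability. By Lemma~\ref{lem:bounds}, problem \eqref{eq:program} has a strictly feasible point. On the feasible set $\mathcal F_{(1,\dots,1)}\le\mathcal M$, so Proposition~\ref{prop:convex} gives a minimizer $\Gamma$. By convexity, every active constraint has negative derivative along the geodesic from $\Gamma$ to the strictly feasible point. The Karush--Kuhn--Tucker theorem then provides $\ell_j\ge0$ with $\grad\mathcal F_\ell=0$ and $\ell_jI_j=0$. By (S2) and Lemma~\ref{lem:collision}, every $\ell_j$ is positive. So the nodes are distinct and every $\kappa_j=1$.

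Conversely, let $\Gamma$ be balanced, with lengths $\ell$. Lemmas~\ref{lem:replace} and~\ref{lem:rigid} give (S2). The gradients of the $I_j$ at $\Gamma$ are linearly independent. Indeed, a nontrivial relation $\sum m_j\grad I_j=0$ would make $\Gamma$ critical for $\mathcal F_{\ell+sm}$ for every real $s$. For some $s$ the vector $\ell+sm$ is nonnegative with a zero entry, and then Lemma~\ref{lem:collision} contradicts (S2). We can therefore decrease all the $I_j$ at once, which proves (S1).

Finally, every feasible $\Gamma'\ne\Gamma$ satisfies
\[
 \mathcal M(\Gamma')\ge\mathcal F_\ell(\Gamma')>\mathcal F_\ell(\Gamma)=\mathcal M(\Gamma).
\]
So $\Gamma$ is the unique solution of \eqref{eq:program}. Independence of the gradients then determines $\ell$.
\end{proof}

\section{Reconstruction of a complete metric}\label{sec:converse}

\begin{theorem}[Reconstruction]\label{thm:converse}
Every toric instanton $(M,g)$ of dimension $n\ge4$ is the quotient metric of a balanced solution, for an integral word and a cubic or quartic end datum.
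\end{theorem}

Together with Theorem~\ref{thm:balance} and Propositions~\ref{prop:einstein}--\ref{prop:end}, this proves Theorem~\ref{thm:main}.

We use three classical facts about a complete manifold with nonnegative Ricci curvature.
\begin{itemize}
\item If it has more than one end, it is the product of a line and a compact manifold \cite{CG}.
\item A positive harmonic function $f$ on a ball of radius $s$ satisfies $|d\log f|\le C(n)/s$ at the centre. In particular, a global positive harmonic function is constant \cite{CY}.
\item If a positive Green function exists, the minimal one tends to zero at infinity \cite{LY}.
\end{itemize}

\subsection{The orbit space}
A compact simply connected Ricci-flat manifold has no Killing fields. Hence $M$ is noncompact, and by the splitting theorem it has one end.

A $k$-dimensional isotropy group embeds in $SO(k+2)$ through its slice representation. It is therefore finite cyclic, a circle or a two-torus. These cases give the interior points, the rods and the corners of the surface $\Sigma=M/T$. Let $M^\circ$ be the preimage of the interior. The meridians of $M\setminus M^\circ$ lie in orbits, so the orbifold fundamental group of the interior of $\Sigma$ is a quotient of $\pi_1(M)$. The interior is thus a disc without cone points, and $M^\circ$ is homotopy equivalent to $T$.

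It follows that $\partial\Sigma$ is nonempty. It is a single line, because $\Sigma$ has one end. The exact sequence
\[
 H_2(M)\longrightarrow H_2(M,M^\circ)=\textstyle\bigoplus_{\mathrm{rods}}\Z\longrightarrow H_1(M^\circ)=\Lambda\longrightarrow0
\]
shows that there are finitely many rods and that their vectors generate $\Lambda$. They form an integral word $W$.

Since a Killing field of the action vanishes somewhere, the twist constants vanish. So the distribution orthogonal to the orbits is integrable, and $\rho=\sqrt{\det G}$ is harmonic on the interior of $\Sigma$ \cite{Harmark}. Let $z$ be a harmonic conjugate. For any function $f$ of two variables,
\begin{equation}\label{eq:laplace}
 \Delta_gf(\rho,z)=|d\rho|_g^2\,\Delta f.
\end{equation}
In particular $z$ is harmonic on $M^\circ$. Its gradient is locally bounded, so it extends to a smooth harmonic function on $M$. It is strictly monotone along $\partial\Sigma$.

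Near a corner, let $r_\pm$ be the radii in normal coordinates on the slice $\mathbb C^2$. Then $G\asymp\diag(r_+^2,r_-^2,1,\dots,1)$, and $\rho$ is $r_+r_-$ times a smooth positive function. Hence $|dz|_g^2\asymp r_+^2+r_-^2$. Since $z$ is invariant and harmonic, $z-z_i$ has leading term a nonzero multiple of $r_+^2-r_-^2$. It follows that $\mu_i^\pm\asymp r_\pm^2$ and $|dz|_g^2\asymp R_i$. Thus $G$ satisfies \eqref{eq:tame}; the case of an open rod is the same with one radius.

\subsection{Global Weyl coordinates}
If a real number $z_*$ were not a value of $z$ on $\partial\Sigma$, then by \eqref{eq:laplace} the function $(\rho^2+(z-z_*)^2)^{-1/2}$ would be positive, harmonic and nonconstant on $M$. So $z$ maps $\partial\Sigma$ onto $\R$.

The function $1/R$ is positive and harmonic away from one orbit, where it blows up. Hence $M$ has a minimal Green function $\mathsf G$. Let $\chi$ vanish near that orbit and equal one outside a compact set. Then
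\[
 \chi/R+\int_M\mathsf G(\cdot,y)\,\Delta_g(\chi/R)(y)\,dy
\]
is harmonic and bounded below, so it is constant. Therefore $1/R$ has a limit at infinity. Following $\partial\Sigma$ shows that the limit is zero.

The map $z+\ii\rho$ is thus proper. By reflection it extends to a proper holomorphic map from the double of $\Sigma$ to $\mathbb C$. It takes real values only on $\partial\Sigma$, so its degree is one. Hence $(\rho,z)$ are global coordinates and $g$ has the form \eqref{eq:weyl}. The gradient estimate for $1/R$ gives
\begin{equation}\label{eq:nu-lower}
 \nu\ge-\log R-C\qquad\text{for large }R.
\end{equation}

\subsection{A gradient bound}
\begin{lemma}\label{lem:gradient}
For large $R$ we have $\rho|\nabla G|\le C$.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:einstein} gives $\Delta\nu=-\frac14|G_z|^2$. This holds in the sense of distributions on $\R^3$, because $\nu=-\log|dz|_g$ is smooth across the open rods and has logarithmic singularities at the nodes. The spherical means of $\nu$ and the bound \eqref{eq:nu-lower} then give radii $s_k\to\infty$ with
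\[
 \int_{R<s_k}|G_z|^2\le Cs_k.
\]

The derivative of $G(\xi)$ along the $g$-gradient of $z$ is $2\operatorname{Hess}_gz(\xi,\xi)$. Hence $|G_z|\le C|dz|_g^{-2}$ on compact sets. So $|G_z|$ is locally bounded on the open rods and is $O(1/R_i)$ at the nodes. It is subharmonic away from the nodes, since it is the norm of a Jacobi field along a harmonic map into a space of nonpositive curvature. The mean value inequality gives $|G_z|\le C/s_k$ on the sphere $R=s_k/2$. The maximum principle then yields $|G_z|\le C\sum_i1/R_i$ everywhere.

The Newtonian potential of $\frac14|G_z|^2$, renormalized by subtracting a constant, is therefore $O(\log R)$ and has gradient $O(1/R)$. It differs from $\nu$ by a harmonic function, which is constant by \eqref{eq:nu-lower}. Hence $|\nabla\nu|\le C/R$. Finally, \eqref{eq:einstein} gives
\[
 \rho^2|G_\rho|^2=4+8\rho\nu_\rho+\rho^2|G_z|^2\le C.\qedhere
\]
\end{proof}

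\subsection{Comparison with quotient metrics}
We compare $G$ with quotient metrics that have the same nodes. For the moment we allow $v_0$ and $v_N$ to be multiplied by nonzero real numbers. If $G'$ belongs to such a metric, then $d(G,G')$ is subharmonic off the axis, and it is locally bounded by \eqref{eq:tame}. It is therefore subharmonic on $\R^3$, as in Weinstein's uniqueness argument \cite{Weinstein}.

\begin{lemma}\label{lem:bounded}
There is such a quotient metric for which $d(G,G')$ is bounded.
\end{lemma}
\begin{proof}
Let $x_s$ be the point $(\rho,z)=(s,0)$. Let $\vartheta(s)$ be the angle between the lines $\R v_0$ and $\R v_N$, measured by $G(x_s)$. We choose radii $s_k\to\infty$ and end data as follows, with all lengths and complements taken for $G(x_{s_k})$.
\begin{itemize}
\item If $\vartheta(s)$ does not tend to zero, take $\vartheta(s_k)$ bounded below. Scale $v_0,v_N$ to squared length $s_k$, and let $\fk_k=\langle v_0,v_N\rangle^\perp$. This datum is quartic, and $\omega_k=0$.
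\item If $\vartheta(s)\to0$, scale $v_0,v_N$ to have equal lengths and nonnegative inner product, with $(v_0+v_N)/2$ of length $s_k$. Let $\fk_k=(v_0+v_N)^\perp$. This datum is cubic, and $\omega_k=2s_k\tan(\vartheta(s_k)/2)=o(s_k)$.
\end{itemize}
In both cases let $h_k$ be the restriction of $G(x_{s_k})$. Denote the model by $G_{\infty,k}$ and the quotient metric by $G_k$. The constants below do not depend on $k$.

By construction $d(G,G_{\infty,k})\le C$ at $x_{s_k}$. The models satisfy $\rho|\nabla G_{\infty,k}|\le C$ for $R\ge\omega_k$. Lemma~\ref{lem:gradient} and \eqref{eq:uniform} therefore give
\[
 d(G,G_k)\le C+C\log(R/\rho)\qquad\text{on the sphere }R=s_k.
\]
The right side has bounded mean. By subharmonicity, $d(G,G_k)\le C$ for $R\le s_k/2$. Using \eqref{eq:uniform} again, we obtain
\begin{equation}\label{eq:annulus}
 d(G,G_{\infty,k})\le C\qquad\text{for }2L+\omega_k\le R\le s_k/2.
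\end{equation}

In the cubic case, the angle between $v_0$ and $v_N$ for $G_{\infty,k}(x_s)$ is $2\arctan(\omega_k/2s)$. Take $s=2L+\omega_k$ in \eqref{eq:annulus}. If $\omega_k$ were unbounded, $\vartheta$ would not tend to zero. So $\omega_k$ is bounded in both cases.

For a fixed large $s$, the forms $G_{\infty,k}(x_s)$ now stay in a compact set. With respect to them, the rescaled $v_0,v_N$ have lengths bounded above and below, $\fk_k$ is the orthogonal complement described above, and $h_k$ is the restriction. A subsequence of the data therefore converges to an end datum. By \eqref{eq:annulus} and \eqref{eq:uniform}, its quotient metric is at bounded distance from $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $G'$ be as in Lemma~\ref{lem:bounded}, with datum $(\fk,h)$. For two solutions of the first equation of \eqref{eq:einstein}, Mazur's identity \cite{Mazur} reads
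\begin{equation}\label{eq:mazur}
 \Delta\tr(GG'^{-1})=\sum_{x=\rho,z}\tr\bigl(K_x^TGK_xG'^{-1}\bigr),\qquad
 K_x=G^{-1}\partial_xG-G'^{-1}\partial_xG'.
\end{equation}
So $\tr(GG'^{-1})$ is bounded and subharmonic on $\R^3$, and its spherical means tend to its supremum.

Pull $G$ and $G'$ back by the dilation of $(\rho,z)$ with factor $s$. At the same time pull them back by the linear map of $\ft$ that fixes $\fk$ and multiplies $v_0$ by $s^{-1}$ in the cubic case, or $v_0,v_N$ by $s^{-1/2}$ in the quartic case. As $s\to\infty$, $G'$ converges to
\[
 \overline G{}'=\rho^2u^2+\overline h\qquad\text{or}\qquad
 \overline G{}'=\mu^+\alpha^2+\mu^-\beta^2+\overline h,
\]
where $\overline h$ is the extension of $h$ with kernel $\R v_0$ or $\langle v_0,v_N\rangle$. By Lemma~\ref{lem:gradient} and elliptic regularity, $G$ converges off the axis, along a sequence, to a harmonic map $\overline G$.

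The function $\tr(\overline G\,\overline G{}'^{-1})$ is constant. By \eqref{eq:mazur}, the matrix $\overline G\,\overline G{}'^{-1}$ is then constant. Since $\overline G$ is symmetric at every point, this matrix sends each constant form in $\overline G{}'$ to a symmetric form with the same kernel. Thus $\overline G$ arises from $\overline G{}'$ by changing $h$ and rescaling $v_0,v_N$.

Let $G''$ be the quotient metric of this new datum. The function $d(G,G'')$ is bounded and subharmonic, and its spherical means tend to zero along a sequence. Hence $G=G''$. By \eqref{eq:einstein}, the two functions $\nu$ differ by a constant.

The metric $g$ has cone angle $2\pi$ for the primitive vectors $v_0,v_N$, and the quotient metric has cone angle $2\pi$ for their rescaled versions. The two scale factors therefore agree up to sign. A dilation of the Weyl coordinates removes this common factor from the model. After that dilation, $G$ is asymptotic to a model for the integral word $W$ itself. By the maximum principle it equals the Gram form of the corresponding quotient metric. The angle on rod $0$ identifies the conformal factors, and smoothness of $g$ gives $\kappa_j=1$ for all $j$.
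\end{proof}

\section{Consequences of the classification}\label{sec:examples}

Except in Section~\ref{subsec:four}, we assume $n\ge5$.

\subsection{Which manifolds carry a metric}
By \eqref{eq:lambda-bounds}, a stable quartic end gives a stable cubic end, with $u=\alpha+\beta$. Theorem~\ref{thm:main} therefore answers the existence question without reference to an end.

\begin{corollary}\label{cor:existence}
The manifold $M_W$ carries a complete invariant Ricci-flat metric if and only if every planar block has $\lambda>1$ and there is a linear form $u$ with
\[
 |u(v_0)|=|u(v_N)|=1,\qquad|u(v_j)|<1\quad(0<j<N).
\]
In that case there is exactly one metric with cubic end for each such $\pm u$ and each Euclidean metric on $\ker u$.
\end{corollary}

For example, let $X$ be a closed simply connected $n$-manifold with an effective $T$-action whose cyclic word is in general position. Removing one orbit over the interior of a rod with vector $v$ leaves a manifold with word $(v,\dots,v)$. It carries a complete invariant Ricci-flat metric exactly when $v$ lies outside the convex hull of the other rod vectors and their negatives. If the rod vectors of $X$ are pairwise nonparallel, at least $n-2$ rods have this property.

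\subsection{Five-dimensional Euclidean black holes}
For $n=5$ and $N=2$ the manifold is $\R^2\times S^3$. The quartic condition is $|\alpha_1|+|\beta_1|<1$, and this case contains the Riemannian Myers--Perry metrics. An interior rod parallel to an exterior one violates (S1), so the rod word of the black ring carries no smooth Riemannian metric. Many other topologies do occur.

\begin{corollary}\label{cor:five}
For every $b\ge0$ there is a complete simply connected Ricci-flat five-manifold with $b_2=b$ that is asymptotic to the quotient of $\R^4\times\R$ by a screw motion.
\end{corollary}
\begin{proof}
The case $b=0$ was just described. For $b\ge1$ let $N=b+2$, and choose an integer $k>2\sqrt N$. In $\Lambda=\Z^3$ take $v_0=(k,0,1)$ and $v_N=(1,k,1)$. Let $v_1,\dots,v_{N-1}$ run cyclically through $(1,0,0),(0,1,0),(0,0,1)$. This word is integral and in general position.

For $\fk=\R(0,0,1)$ we have $|\alpha_j|,|\beta_j|\le1/k$ for $0<j<N$, so \eqref{eq:lambda-bounds} gives (S1). The pair $v_0,v_N$ extends to a basis of $\Z^3$, so the model is a quotient of the stated form.
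\end{proof}

\begin{corollary}\label{cor:bundle}
Let $Y$ be the minimal resolution of $\mathbb C^2/H$, where $H\subset U(2)$ is a nontrivial finite cyclic group acting freely on $S^3$. Let $P\to Y$ be a circle bundle whose degrees on the exceptional curves are nonzero and have greatest common divisor one. If $H\not\subset SU(2)$, then for every prescribed limiting length of the fibre, $P$ carries exactly one complete $T^3$-invariant Ricci-flat metric of quartic volume growth. If $H\subset SU(2)$, it carries no such metric with fibres of bounded length.
\end{corollary}
\begin{proof}
Let $f$ generate the fibre. The word of $P$ satisfies $v_{j-1}-k_jv_j+v_{j+1}=\pm m_jf$, where $-k_j\le-2$ are the self-intersections and $m_j$ are the degrees. It is integral and in general position.

For $\fk=\R f$, its image is the fan of $Y$, and Lemma~\ref{lem:bounds} gives $\lambda=\max_{0<j<N}(\alpha_j+\beta_j)$. The sequence $\alpha_j+\beta_j$ is convex and equals one at both ends. Hence $\lambda<1$ unless every $k_j=2$, which is the case $H\subset SU(2)$.
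\end{proof}

\subsection{Product ends}
The model is the product of $\R^3$ or $\R^4$ with a flat torus when $\Lambda$ is the direct sum of $\Lambda\cap\fk$ and $\Z v_0+\Z v_N$.

\begin{corollary}\label{cor:product}
The only toric instanton with product end $\R^4\times S^1$ is the Schwarzschild--Tangherlini metric. For every flat torus $F$ of dimension at least two, there are toric instantons with arbitrarily large $b_2$ and end $\R^3\times F$, and likewise with end $\R^4\times F$.
\end{corollary}
\begin{proof}
For a product end the numbers $u_j$, or $\alpha_j$ and $\beta_j$, are integers. So (S1) holds exactly when all interior vectors lie in $\fk$. If $\dim\fk=1$, this forces $N=2$, and uniqueness identifies the metric.

If $\dim\fk\ge2$, let the interior vectors run cyclically through a basis of $\Lambda\cap\fk$. For $\dim\fk\ge3$ the word is in general position. For $\dim\fk=2$, the coefficients $(\alpha_j,\beta_j)$ of a planar block alternate between $(1,0)$ and $(0,1)$.

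Suppose such a block had all $\kappa_j\le1$. Pass to the cubic form with $u=\alpha+\beta$, as in the proof of Lemma~\ref{lem:bounds}. The equality case makes the vectors $e_{i-1}-e_i$ mutually orthogonal. Their sum is $\epsilon$, so $t$ is positive on each of them. But $t=\frac12(\alpha-\beta)$ by \eqref{eq:pairing}, and its values on these vectors alternate in sign. Hence $\lambda>1$.
\end{proof}

\subsection{Dimension four}\label{subsec:four}
For $r=2$ the cubic ends are the asymptotically flat and locally flat ends. Theorem~\ref{thm:converse} applies, and it remains to examine balanced solutions with $h=t^2$.

For such a solution, \eqref{eq:matrix} shows that the orthogonal matrix taking $a|_E$ to $b|_E$ commutes with $\diag(z_i)$. So $b_i=\pm a_i$ on $E$, and the vector dual to $a_i$ is a combination of $e_{i-1}$ and $e_i$ with nonzero coefficients. This gives $\kappa_j=|u_j|$, and we may choose signs so that every $u_j=1$. The vectors $e_{i-1}-e_i$ are then orthogonal, and $t$ is positive on each. For an integral word, the primitive vectors $v_i-v_{i-1}$ therefore all equal one vector $f\in\fk$.

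The words $v_j=v_0+jf$ with $f\in\fk$ are those of the multi-Taub--NUT metrics. For all other integral words with a cubic end, parts (2) and (3) of Theorem~\ref{thm:main} hold for $n=4$ as well. No collision hypotheses are required. A block of three vectors with middle self-intersection $k\ne0$ has $\lambda=2/|k|$, so (S2) contains the restriction of self-intersections to $-1,0,1$ found in \cite{Aksteiner}.

A quartic end in dimension four is ALE. There $\mathcal M=0$, and a balanced solution requires $\lambda(W)$ to equal one exactly. Whether this happens for an integral word other than those of Gibbons and Hawking remains open.

\begin{thebibliography}{99}
\bibitem{Aksteiner} S.~Aksteiner, \emph{Pure spinor factorization of Belinski--Zakharov solitons and regular gravitational instantons}, arXiv:2611.03750.
\bibitem{ADN} L.~Andersson, M.~Dahl and G.~Nilsson, \emph{On the Geroch conjecture for toric gravitational instantons}, arXiv:2610.41875.
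\bibitem{ADN4} L.~Andersson, M.~Dahl and G.~Nilsson, \emph{Toric gravitational instantons with four fixed points}, arXiv:2611.05333.
\bibitem{ADNBKN} L.~Andersson, M.~Dahl and G.~Nilsson, \emph{On the toric Bando--Kasue--Nakajima conjecture}, arXiv:2611.21430.
\bibitem{ADHM} M.~F. Atiyah, V.~G. Drinfeld, N.~J. Hitchin and Yu.~I. Manin, \emph{Construction of instantons}, Phys. Lett. A \textbf{65} (1978), 185--187.
\bibitem{CG} J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971), 119--128.
\bibitem{ChenDong} X.~Chen and C.~Dong, \emph{Einstein metrics with torus symmetry on $S^4$ and $\R^4$}, arXiv:2610.12210.
\bibitem{ChenTeo} Y.~Chen and E.~Teo, \emph{A new AF gravitational instanton}, Phys. Lett. B \textbf{703} (2011), 359--362.
\bibitem{CY} S.~Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.
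\bibitem{DMT} M.~Dunajski, L.~Mason and P.~Tod, \emph{The twistor construction of toric gravitational instantons}, arXiv:2610.41867.
\bibitem{EHO} H.~Elvang, T.~Harmark and N.~A. Obers, \emph{Sequences of bubbles and holes: new phases of Kaluza--Klein black holes}, arXiv:hep-th/0407050.
\bibitem{Harmark} T.~Harmark, \emph{Stationary and axisymmetric solutions of higher-dimensional general relativity}, Phys. Rev. D \textbf{70} (2004), 124002.
\bibitem{HY} S.~Hollands and S.~Yazadjiev, \emph{A uniqueness theorem for stationary Kaluza--Klein black holes}, Comm. Math. Phys. \textbf{302} (2011), 631--674.
\bibitem{KKRW} V.~Kakkat, M.~Khuri, J.~Rainone and G.~Weinstein, \emph{The geometry and topology of stationary multi-axisymmetric vacuum black holes in higher dimensions}, arXiv:2203.08325.
\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 233--243.
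\bibitem{KRWY} M.~Khuri, M.~Reiris, G.~Weinstein and S.~Yamada, \emph{Gravitational solitons and complete Ricci flat Riemannian manifolds of infinite topological type}, arXiv:2204.08048.
\bibitem{KWY} M.~Khuri, G.~Weinstein and S.~Yamada, \emph{Stationary vacuum black holes in 5 dimensions}, arXiv:1711.05229.
\bibitem{KL} H.~K. Kunduri and J.~Lucietti, \emph{Existence and uniqueness of asymptotically flat toric gravitational instantons}, arXiv:2107.02540.
\bibitem{LiSun} M.~Li and S.~Sun, \emph{Gravitational instantons and harmonic maps}, arXiv:2507.15284.
\bibitem{LiSunCompact} M.~Li and S.~Sun, \emph{Compact toric Einstein four-manifolds}, arXiv:2610.10425.
\bibitem{LY} P.~Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.
\bibitem{Mazur} P.~O. Mazur, \emph{Proof of uniqueness of the Kerr--Newman black hole solution}, J. Phys. A \textbf{15} (1982), 3173--3180.
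\bibitem{OR} P.~Orlik and F.~Raymond, \emph{Actions of the torus on 4-manifolds. I}, Trans. Amer. Math. Soc. \textbf{152} (1970), 531--559.
\bibitem{Weinstein} G.~Weinstein, \emph{On rotating black holes in equilibrium in general relativity}, Comm. Pure Appl. Math. \textbf{43} (1990), 903--948.
\end{thebibliography}

\end{document}
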